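\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\def\cit{{\mathbb C}}
\def\qit{{\mathbb Q}}
\def\zit{{\mathbb Z}}
\def\pit{{\mathbb P}}
\def\fit{{\mathbb F}}
\def\cO{{\mathcal O}}
\def\cC{{\mathcal C}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\cW{{\mathcal W}}
\def\cY{{\mathcal Y}}
\def\Kb{{\overline K}}
\def\nr{{\mathrm{nr}}}

\title[Higher Chow groups of a product of elliptic curves]{The higher Chow groups with $\zit/\ell$-coefficients of a product of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Extending a theorem of Diaz, we prove that for any product $X$ of $n$ elliptic curves over an algebraically closed field of characteristic $0$ and any prime $\ell$, the group $CH^{d}(X,m;\zit/\ell)$ is infinite exactly when $m+2\le d\le n-1$. The same holds for generic products in odd characteristic $p\ne\ell$, and for certain products of simple Jacobians of arbitrarily large dimension.
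\end{abstract}
\maketitle

\section{Introduction}

Building on work of Schoen \cite{S3}, Rosenschon--Srinivas \cite{RS} and Totaro \cite{T}, Diaz \cite{D} showed that a product $X$ of $n$ very general complex elliptic curves has $CH^{d}(X)\otimes\zit/\ell$ infinite whenever $2\le d\le n-1$. This group is the case $m=0$ of Bloch's higher Chow group with finite coefficients,
\[ CH^{d}(X,m;\zit/\ell)=H^{2d-m}_{\mathcal M}(X,\zit/\ell(d)). \]
We determine every bidegree in which these groups are infinite. In characteristic $0$ we need no hypothesis on the curves.

\begin{Thm}\label{1}
Let $k$ be an algebraically closed field, $\ell$ a prime invertible in $k$, and $X=E_{1}\times\dots\times E_{n}$ a product of elliptic curves over $k$. Assume that either
\begin{enumerate}[label=(\roman*)]
\item $\operatorname{char}k=0$, or
\item $\operatorname{char}k>2$ and $k$ has an absolute value with $|j(E_{i})|>1$ for all $i$.
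\end{enumerate}
Then, for $d,m\ge0$,
\begin{equation}\label{range}
CH^{d}(X,m;\zit/\ell)\ \text{is infinite}\iff m+2\le d\le n-1.
\end{equation}
\end{Thm}

\noindent Condition (ii) holds if the $j(E_{i})$ are algebraically independent over $\fit_{p}$, or if they are equal and transcendental. Some condition is needed in characteristic $p$, since there the cube of the Fermat cubic has $CH^{2}\otimes\zit/\ell$ finite \cite[Theorem 0.2]{S3}.

Case (i) is the genus one instance of the following theorem.

\begin{Thm}\label{2}
Let $k$ be algebraically closed of characteristic $0$ and let $N\ge2$. Let $a_{1},a_{2},a_{3}\in k^{\times}$ be such that the eight products $a_{I}=\prod_{i\in I}a_{i}$, $I\subset\{1,2,3\}$, are distinct, and let $C_{i}$ be the smooth projective curve of genus $N-1$ given by
\begin{equation}\label{curve} y_{i}^{2}=(x_{i}^{N}-1)(x_{i}^{N}-a_{i}). \end{equation}
Let $X$ be an Abelian variety, or a product of curves of positive genus, of dimension $n$. Suppose there is a morphism $f:C_{1}\times C_{2}\times C_{3}\to X$ whose differential is injective at some point with $x_{1}=x_{2}=x_{3}=0$. Then \eqref{range} holds for every prime $\ell$.
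\end{Thm}

\noindent For example, let $h\ge7$ be prime and let $P$ be the polynomial with $P(x+x^{-1})=x^{h}+x^{-h}$. For $N=2h$, the curve \eqref{curve} can be rescaled to $y^{2}=x^{4h}+cx^{2h}+1$. It maps to $D_{c}:v^{2}=P(u)+c$ by $(u,v)=(x^{2}+x^{-2},y/x^{h})$, and this map is unramified at $x=0$. So Theorem \ref{2} applies to $J(D_{c_{1}})\times J(D_{c_{2}})\times J(D_{c_{3}})$ for all $(c_{1},c_{2},c_{3})$ in a dense Zariski open set. For transcendental $c$, the Jacobian $J(D_{c})$ is simple of dimension $(h-1)/2$ \cite{TTV}. Thus, already for $m=0$, Diaz's conclusion extends to Abelian varieties all of whose simple factors have dimension as large as we please.

\begin{Cor}\label{3}
For $X$ and $\ell$ as in either theorem, the unramified cohomology group $H^{q}_{\nr}(X,\zit/\ell)$ is infinite if and only if $3\le q\le n$.
\end{Cor}

The finiteness half of \eqref{range} is known for all smooth varieties. Alexandrou and Zhou \cite[Corollary 1.5]{AZ} showed that every bidegree in the range is attained by some complex variety. Like Schoen in \cite{S2}, they take exterior products with very general elliptic curves, so their argument requires transcendental parameters. Over $\overline{\qit}$, the group $CH^{2}(E^{3})\otimes\zit/\ell$ was known to be infinite for the Fermat cubic $E$ and $\ell>5$, by Schoen \cite{S3} and Scavia \cite{Sc}. Shnidman and Sweeting \cite[Theorem C]{ShS} proved that the Griffiths group of $E^{3}_{\overline{\qit}}$ has infinite rank for many Legendre curves over $\qit$.

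Two questions remain open here. For $m\ge1$, the group in \eqref{range} is an extension of $CH^{d}(X,m-1)[\ell]$ by $CH^{d}(X,m)\otimes\zit/\ell$, and we do not decide which of the two is infinite. We also prove nothing about very general Abelian varieties of dimension $\ge4$.

The proof runs as follows. A quotient of $Y=C_{1}\times C_{2}\times C_{3}$ is birational to a pencil of $K3$ surfaces whose monodromy contains a reflection. Over a finite field, the Tate conjecture then provides an extra divisor on every fiber where Frobenius has determinant $-1$. These divisors lift, and they give homologically trivial $1$-cycles on $Y$, hence unramified classes of degree $3$. Their Abel--Jacobi invariants can be prescribed by Chebotarev's theorem. It follows that a certain summand $T\subset H^{3}(Y)$ becomes torsion in every finitely generated Galois quotient of the module of these classes (Proposition \ref{key}). A statement of this form can be carried through cup products and correspondences, which is why all bidegrees can be treated together. It only remains to check that the resulting cohomology classes on $X$ survive at the generic point, and this is done in the Appendix.

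The idea of finding divisors in closed fibers by Chebotarev's theorem and then lifting them is due to Schoen \cite{S1,S3}, who applied it to complex multiplication cycles. The pairing formula in Lemma \ref{approx} is of the kind used by Scavia and Suzuki \cite{SS}. Divisors on $K3$ surfaces forced by the Tate conjecture are also lifted in \cite{BHT}. The two results in the Appendix are variants of the theorems of Bloch--Esnault \cite{BE} and Farb--Kisin--Wolfson \cite{FKW}, and of an argument of Gabber \cite{CT}.

\section{Construction of the cycles}

Fix $N\ge2$ and a prime $\ell$. Let $M\subset\operatorname{Spec}\zit[1/2N\ell][a_{1},a_{2},a_{3}]$ be the open subscheme on which the $a_{i}$ and the differences $a_{I}-a_{J}$, $I\ne J$, are invertible. Equation \eqref{curve} defines smooth projective curves $\cC_{i}\to M$ with involutions $\iota_{i}:y_{i}\mapsto-y_{i}$. We set
\[ \cY=\cC_{1}\times_{M}\cC_{2}\times_{M}\cC_{3},\qquad B=\{(a,t)\in M\times\mathbb G_{m}\ |\ t^{N}\ne a_{I}\text{ for all }I\}. \]
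Over $B$, consider the double plane
\begin{equation}\label{six}
z^{2}=(u_{1}-u_{2})(u_{1}-a_{1}u_{2})(u_{2}-u_{3})(u_{2}-a_{2}u_{3})(t^{N}u_{3}-u_{1})(t^{N}u_{3}-a_{3}u_{1}).
\end{equation}
Blow up the $15$ intersection points of the six branch lines in $\pit^{2}_{B}$. Let $\pi:\cS\to B$ be the induced double cover, branched along the strict transforms of the lines, and let $\iota$ be its covering involution. There is a rational map $\rho:\cY\dashrightarrow\cS$ over $M$ given by
\[ t=x_{1}x_{2}x_{3},\qquad(u_{1},u_{2},u_{3})=(x_{1}^{N}x_{2}^{N},x_{2}^{N},1),\qquad z=u_{1}u_{2}u_{3}\,y_{1}y_{2}y_{3}. \]
We write $Y_{a}$, $B_{a}$, $\cS_{a}$ for the fibers over a point $a$ of $M$, and $S_{b}$ for the fiber of $\pi$ over a point $b$ of $B$. Let
\[ \cH=R^{2}\pi_{*}\zit_{\ell}(1),\qquad\cW=\ker(1+\iota)\subset\cH, \]
with stalks $H$ and $W$. The intersection form on $H$ is denoted by $\langle\ ,\ \rangle$. Finally, let $G$ be the group of automorphisms $(x_{i},y_{i})\mapsto(\zeta_{i}x_{i},\epsilon_{i}y_{i})$ of a geometric fiber $Y_{a}$, where $\zeta_{i}\in\mu_{N}$, $\epsilon_{i}=\pm1$ and $\zeta_{1}\zeta_{2}\zeta_{3}=\epsilon_{1}\epsilon_{2}\epsilon_{3}=1$.

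\begin{Lem}\label{basics}
The morphism $\pi$ is a smooth projective family of $K3$ surfaces, and $\cW$ has rank $6$. On each geometric fiber over $M$, the map $\rho$ is birationally the quotient by $G$, and $\rho\circ\iota_{i}=\iota\circ\rho$.
\end{Lem}
\begin{proof}
The six lines form three pairs. Each pair meets at a coordinate point which lies on none of the other four lines. For one line from each pair, the determinant of the three linear forms is $t^{N}-a_{I}$ for some $I$, and each $I$ occurs once. So over $B$ no three lines are concurrent, and $S_{b}$ is the minimal resolution of a double sextic with $15$ nodes. Its quotient by $\iota$ has second Betti number $16$, so $W$ has rank $22-16=6$. The function field of $\cS_{a}$ is generated by $t$, $x_{1}^{N}$, $x_{2}^{N}$ and $y_{1}y_{2}y_{3}$. It is fixed by $G$ and has index $4N^{2}=|G|$ in that of $Y_{a}$. The last identity is clear.
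\end{proof}

Let $\Gamma\subset\cS\times_{M}\cY$ be the closure of the graph of $\rho$. It is a cycle of codimension $3$, flat over $\zit$, on a smooth $\zit$-scheme. Its class in the Chow group can therefore be pulled back, compatibly with its \'etale class, to a correspondence $\Gamma_{b}\in CH^{3}(S_{b}\times Y_{a})$ for any field-valued point $b$ of $B$ over $a$. If $\cL$ is a line bundle on $S_{b}$ whose class lies in $W$, we define
\begin{equation} \boxed{\gamma(b,\cL):=\Gamma_{b*}c_{1}(\cL)\in CH^{2}(Y_{a}).} \end{equation}
The same formula defines an \'etale cohomology class when $b$ has values in a ring, and this class commutes with base change.

By Lemma \ref{basics}, the geometric cohomology class of $\gamma(b,\cL)$ is anti-invariant under $\iota_{1}\iota_{2}\iota_{3}$. This involution acts trivially on the torsion-free group $H^{4}(Y_{a},\zit_{\ell}(2))$. Hence $\gamma(b,\cL)$ is homologically trivial.

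\section{The monodromy of $\cW$}

In this section $a$ is a geometric point of $M$, of any characteristic. We put
\[ V=H^{3}(Y_{a},\zit_{\ell}(2)),\qquad T=\big(H^{1}(C_{1},\zit_{\ell})\otimes H^{1}(C_{2},\zit_{\ell})\otimes H^{1}(C_{3},\zit_{\ell})\big)^{G}(2)\subset V. \]
Thus $T$ is the part of $V$ which is invariant under $G$ and anti-invariant under each $\iota_{i}$. A subscript $\qit$ denotes tensor product with $\qit$. Since $B_{a}$ is an affine curve and $R^{1}\pi_{*}=R^{3}\pi_{*}=0$, the cycle $\Gamma$ induces a map
\[ \Gamma^{*}:V(-1)\to H^{3}(\cS_{a},\zit_{\ell}(1))=H^{1}(B_{a},\cH), \]
which takes $T(-1)_{\qit}$ into $H^{1}(B_{a},\cW_{\qit})$.

\begin{Prop}\label{mono}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The image of $\pi_{1}(B_{a})$ is Zariski dense in the orthogonal group $O(W_{\qit})$.
\item The map $\Gamma^{*}:T(-1)_{\qit}\to H^{1}(B_{a},\cW_{\qit})$ is injective.
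\end{enumerate}
\end{Prop}
\begin{proof}
The scheme $B$ is the complement in $\pit^{1}_{M}$ of a divisor which is finite \'etale over $M$, and $M$ is regular and connected with generic point of characteristic $0$. So all finite \'etale covers of $B$ are tame along the boundary. By \cite[XIII, \S2]{SGA}, the monodromy group of $\cH$ on $B_{a}$ does not depend on $a$, and the groups $H^{1}(B_{a},\cH/\ell^{r})$ are the stalks of a locally constant sheaf on $M$. We may therefore take $a$ to be a general complex point and use singular cohomology.

For (a), note that $B_{\cit}$ dominates the configuration space of six lines in $\pit^{2}$. Indeed, given six general lines in three pairs, take the three intersection points as coordinate points and rescale the coordinates to reach the form \eqref{six}. By \cite{MSY}, the monodromy group of the double planes over this configuration space is an arithmetic subgroup of $O(2,4)$. By the Borel density theorem, the Zariski closure of the image of $\pi_{1}(B_{\cit})$ contains $SO(W_{\cit})$. The image of $\pi_{1}(B_{a})$ is normal in $\pi_{1}(B_{\cit})$, so its closure is normalized by $SO(W_{\cit})$. All reflections are conjugate under $SO(W_{\cit})$ and they generate $O(W_{\cit})$. It is thus enough to find one reflection in the image of $\pi_{1}(B_{a})$.

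Let $g$ be the local monodromy at a root of $t^{N}=a_{I}$. Exactly one triple of lines becomes concurrent there, and near the triple point the family has the form
\[ z^{2}=uv(u+v-\epsilon), \]
with $\epsilon$ a local coordinate on the $t$-line. Let $\Delta$ be the second rational homology of the local nearby fiber, with its three nodes resolved. As the singularity has type $D_{4}$, the space $\Delta$ is negative definite of rank $4$. Its $\iota$-invariant part is spanned by the three exceptional curves, so its anti-invariant part is a line $\qit\delta$ with $\langle\delta,\delta\rangle\ne0$. The image of $g-1$ lies in $\Delta$, whence $(g-1)W\subset\qit\delta$. Rotating $(u,v,\epsilon,z)$ with weights $(1,1,1,3/2)$ shows that $g$ acts on $\Delta$ as $\iota$. So $g\delta=-\delta$, and $g$ is a reflection of $W_{\qit}$.

For (b), recall that the forms $x_{i}^{j}\,dx_{i}/y_{i}$, $0\le j\le N-2$, are a basis of $H^{0}(C_{i},\Omega^{1})$. Hence $H^{1}(C_{i},\cit)$ is the sum, over the nontrivial characters $\chi$ of $\mu_{N}$, of eigenspaces $H^{1}(C_{i})_{\chi}$ of rank $2$, each containing a holomorphic form. Thus
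\[ T_{\cit}=\bigoplus_{\chi\ne1}T_{\chi},\qquad T_{\chi}=H^{1}(C_{1})_{\chi}\otimes H^{1}(C_{2})_{\chi}\otimes H^{1}(C_{3})_{\chi}. \]
At $a_{i}=1$ the curve $C_{i}$ degenerates to two rational curves meeting in $N$ nodes. The local monodromy there is unipotent, and its logarithm has rank $N-1$, so it is nontrivial on every $H^{1}(C_{i})_{\chi}$. These local systems are semisimple \cite[4.2.6]{De1}, hence irreducible. Since $\pi_{1}(M_{\cit})$ surjects onto $\pi_{1}(\cit\setminus\{0,1\})^{3}$, each $T_{\chi}$ is an irreducible local system on $M_{\cit}$.

The map $\Gamma^{*}$ is a morphism of local systems on $M_{\cit}$, equivariant for the action of $\mu_{N}$ on $x_{1}$ and $t$. So it suffices to see that it is nonzero on each $T_{\chi}$. Let $\omega\in T_{\chi}$ be a nonzero holomorphic $3$-form. Over a dense open subset of $\cS_{a}$, the map $\rho$ is an \'etale $G$-cover and $\rho^{*}\Gamma^{*}\omega=|G|\,\omega$. The class of $\omega$ is nonzero on every dense Zariski open subset of $Y_{a}$ \cite[3.2.13]{De1}. Hence $\Gamma^{*}\omega\ne0$.
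\end{proof}

\begin{Cor}\label{generic}
No line bundle on a geometric generic fiber of $\cS_{a}\to B_{a}$ has as its class a nonzero element of $W$.
\end{Cor}
\begin{proof}
Such a class would be fixed by an open subgroup of $\pi_{1}(B_{a})$, hence by $SO(W_{\qit})$.
\end{proof}

For $\omega\in V(-1)$, let $\xi_{\omega}:\pi_{1}(B_{a})\to H$ be a cocycle representing $\Gamma^{*}\omega$. If $g\in\pi_{1}(B_{a})$ fixes $\lambda\in W$, then $\langle\xi_{\omega}(g),\lambda\rangle$ does not depend on the choice of cocycle. By Poincar\'e duality there is a unique $\tau(g,\lambda)\in V$ such that
\[ \langle\omega,\tau(g,\lambda)\rangle=\langle\xi_{\omega}(g),\lambda\rangle\qquad\text{for all }\omega\in V(-1). \]
It lies in $T$ by Lemma \ref{basics}. Over $\cit$, it is the image of the tube swept out by $\lambda$ along the loop $g$, as in \cite{Sn}.

\begin{Def}
We call $\tau(g,\lambda)$ a {\em simple tube} if $\lambda\ne0$, the determinant of $g$ on $W$ is $-1$, and $1$ is a simple root of its characteristic polynomial on $W$.
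\end{Def}

\begin{Lem}\label{span}
The simple tubes span $T_{\qit}$ over $\qit_{\ell}$.
\end{Lem}
\begin{proof}
The pairing between $T(-1)_{\qit}$ and $T_{\qit}$ is perfect. So let $0\ne\omega\in T(-1)_{\qit}$; we must find a simple tube not orthogonal to $\omega$. Choose $\xi_{\omega}$ with values in $W_{\qit}$, and let $Q$ be the Zariski closure of the image of
\[ \pi_{1}(B_{a})\to W_{\qit}\rtimes O(W_{\qit}),\qquad g\mapsto(\xi_{\omega}(g),g). \]
By Proposition \ref{mono}(a), $Q$ maps onto $O(W_{\qit})$, with kernel $0$ or $W_{\qit}$. In the first case $Q$ is reductive and so fixes a point of the affine space $W_{\qit}$. Then $\xi_{\omega}$ is a coboundary, against Proposition \ref{mono}(b). Hence $Q$ is the whole group.

An orthogonal transformation $g$ of determinant $-1$ in even dimension has $1$ as an eigenvalue, and for general such $g$ this eigenvalue is simple. The pairs $(x,g)$ with $g$ of this kind and $x\notin(g-1)W_{\qit}$ form a nonempty open subset of $Q$, which therefore contains some $(\xi_{\omega}(g),g)$. If $\lambda$ generates $W^{g}$, then $(g-1)W_{\qit}=\lambda^{\perp}$, so $\langle\xi_{\omega}(g),\lambda\rangle\ne0$.
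\end{proof}

\section{Nontriviality of the cycles}

Now let $K$ be a finitely generated field, $G_{K}=\operatorname{Aut}(\Kb/K)$, $a\in M(K)$ and $Y=Y_{a}$. We take $V$ and $T$ for $Y_{\Kb}$, and set
\[ \cU=\varinjlim_{Z}H^{3}(Y_{\Kb}\setminus Z,\zit_{\ell}(2)), \]
where $Z$ runs over the closed subsets of dimension $\le1$. Purity gives an exact sequence of $G_{K}$-modules
\[ 0\to V\to\cU\xrightarrow{\partial}Z^{2}(Y_{\Kb})\otimes\zit_{\ell}\to H^{4}(Y_{\Kb},\zit_{\ell}(2)). \]
The purpose of this section is to prove the following.

\begin{Prop}\label{key}
Let $\Phi:\cU\to\Sigma$ be a homomorphism of $\zit_{\ell}[G_{K}]$-modules whose image is finitely generated over $\zit_{\ell}$. Then $\Phi(T)$ is torsion.
\end{Prop}

We first embed $K$ in a local field $F$, with ring of integers $\cO$ and finite residue field $\kappa$, so that $a\in M(\cO)$. For this, choose a ring $R$ with fraction field $K$ which is \'etale over a polynomial ring over $\zit$ or $\fit_{p}$ and has $a\in M(R)$. Let $\kappa$ be the residue field of a maximal ideal of $R$, and let $\cO$ be the ring of Witt vectors or of power series over $\kappa$, respectively. Lift the images of the variables to algebraically independent elements of $\cO$. Hensel's lemma then gives an injection $R\to\cO$.

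Fix $\Kb\subset\overline F$ and a lift $\sigma\in G_{F}$ of the arithmetic Frobenius. We identify $V$ with $H^{3}(Y_{\overline\kappa},\zit_{\ell}(2))$. By the Riemann hypothesis for curves, no eigenvalue of $\sigma$ on $V$ is a root of unity. For $w\in\cU$, choose $e\ge1$ such that $\sigma^{e}$ fixes $\partial w$. Then $\sigma^{e}w-w\in V$, and we define
\[ \nu(w)=(\sigma^{e}-1)|_{V_{\qit}}^{-1}\,(\sigma^{e}w-w)\in V_{\qit}. \]
This is the unique element of $V_{\qit}$ for which $w-\nu(w)\in\cU_{\qit}$ is fixed by a power of $\sigma$. So $\nu$ is independent of $e$, is linear, commutes with $\sigma$ and is the identity on $V$. We shall use the cycles $\gamma(b,\cL)$ to show that $\nu(\cU)\supset T_{\qit}$.

\begin{Lem}\label{lift}
Let $\kappa_{0}\subset\overline\kappa$ be a finite extension of $\kappa$, let $b_{0}\in B_{\kappa}(\kappa_{0})$, and let $\cL_{0}$ be a line bundle on $S_{b_{0}}$ whose class is a nonzero element of $W$. Then $(b_{0},\cL_{0})$ lifts to a pair $(b,\cL)$, with $b$ over $a$, defined over the ring of integers of a finite extension $F'\subset\overline F$ of $F$. The base change of $(b,\cL)$ to $\overline F$ is defined over $\Kb$.
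\end{Lem}
\begin{proof}
Let $\cO_{0}$ be the unramified extension of $\cO$ with residue field $\kappa_{0}$. The completed local ring of $B_{\cO_{0}}$ at $b_{0}$ is $\cO_{0}[[s]]$. In a formal deformation of a $K3$ surface, the locus to which a line bundle extends is cut out by one equation (\cite[\S1]{De2}, \cite[Chapter 9, \S5]{H}). Together with Grothendieck's existence theorem, this gives a nonunit $\varphi\in\cO_{0}[[s]]$ such that $\cL_{0}$ extends over $\cO_{0}[[s]]/(\varphi)$.

If $\varphi$ vanished in $\kappa_{0}[[s]]$, then $\cL_{0}$ would extend over $\kappa_{0}[[s]]$, contradicting Corollary \ref{generic} over $\overline\kappa$. By Weierstrass preparation, $\varphi$ therefore has a zero in the maximal ideal of a finite extension $F'$. This gives $(b,\cL)$. By Corollary \ref{generic} over $\Kb$, the coordinate $t(b)$ is algebraic over $K$. Finally, the Picard group of a $K3$ surface does not change under extension of algebraically closed fields.
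\end{proof}

\begin{Lem}\label{approx}
Let $\tau=\tau(g,\lambda)$ be a simple tube for $B_{\overline\kappa}$ and let $r\ge1$. There exist $e\ge1$ and $w\in\cU$ such that $\sigma^{e}$ acts trivially on $V/\ell^{r}$ and
\[ (\sigma^{e}-1)\nu(w)\in\tau+\ell^{r}V. \]
\end{Lem}
\begin{proof}
We begin by noting that, for $r'\ge r$ large enough, every isometry $g'$ of $W$ with $g'\equiv g\bmod\ell^{r'}$ fixes a nonzero vector in $\lambda+\ell^{r}W$. Indeed, $\det g'=-1$, so the characteristic polynomial of $g'$ is $(x-1)\psi(x)$, with $\psi(1)\ne0$ by continuity. The vector $\psi(g')\lambda/\psi(1)$ is fixed by $g'$, depends continuously on $g'$, and equals $\lambda$ when $g'=g$.

Let $\kappa'$ be a finite extension of $\kappa$ whose absolute Galois group acts trivially on $V/\ell^{r}$, hence also on the dual group $H^{3}(Y_{\overline\kappa},\zit/\ell^{r}(1))$. As $\kappa'$ has cohomological dimension $1$, each of the finitely many elements $\omega$ of the latter group lifts to a class $\eta_{\omega}\in H^{3}(Y_{\kappa'},\zit/\ell^{r}(1))$. Since $R^{3}\pi_{*}=0$, the Leray spectral sequence maps $\Gamma^{*}\eta_{\omega}$ to $H^{1}(B_{\kappa'},\cH/\ell^{r})$. Represent the image by a cocycle
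\[ \tilde\xi_{\omega}:\pi_{1}(B_{\kappa'})\to H/\ell^{r}. \]
Its restriction to $\pi_{1}(B_{\overline\kappa})$ represents $\Gamma^{*}\omega$.

The action on $H/\ell^{r'}$ and all the $\tilde\xi_{\omega}$ factor through one finite quotient of $\pi_{1}(B_{\kappa'})$. By Chebotarev's theorem, there is a point $b_{0}$ of $B_{\kappa'}$, over a finite extension $\kappa_{0}$ of $\kappa'$, whose Frobenius element $g'$ has the same image as $g$ in this quotient, for a suitable path to the base point. Put $e=[\kappa_{0}:\kappa]$.

The Tate conjecture holds for $K3$ surfaces over finite fields of odd characteristic \cite{MP}. For divisors it implies its integral form, so $\operatorname{Pic}(S_{b_{0}})\otimes\zit_{\ell}=H^{g'}$. Taking kernels of $1+\iota$, we see that classes of line bundles are dense in $W^{g'}$. By the first paragraph, there is a line bundle $\cL_{0}$ on $S_{b_{0}}$ whose class $\mu$ is nonzero and lies in $\lambda+\ell^{r}W$.

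The cycle $\gamma(b_{0},\cL_{0})$ is homologically trivial, so its \'etale class lies in $H^{1}(\kappa_{0},V)$. Let $c_{0}$ be a cocycle representing it. Write $\operatorname{tr}$ for pushforward to $\operatorname{Spec}\kappa_{0}$. By the projection formula,
\[ \operatorname{tr}\big(\eta_{\omega}\cup\gamma(b_{0},\cL_{0})\big)=\operatorname{tr}\big(\Gamma_{b_{0}}^{*}\eta_{\omega}\cup c_{1}(\cL_{0})\big)\in H^{1}(\kappa_{0},\zit/\ell^{r}). \]
Evaluate both sides at Frobenius, using the multiplicativity of the Hochschild--Serre spectral sequences of $Y_{\kappa_{0}}$ and $S_{b_{0}}$. Up to a sign independent of $\omega$, we get
\[ \pm\langle\omega,c_{0}(\sigma^{e})\rangle=\langle\tilde\xi_{\omega}(g'),\mu\rangle=\langle\tilde\xi_{\omega}(g),\lambda\rangle=\langle\omega,\tau\rangle\quad\text{in }\zit/\ell^{r}. \]
Hence $c_{0}(\sigma^{e})\equiv\pm\tau\bmod\ell^{r}V$.

Lift $(b_{0},\cL_{0})$ to $(b,\cL)$ by Lemma \ref{lift}. After enlarging $F'$, we can represent $\gamma(b,\cL)$ by a cycle defined over both $F'$ and $\Kb$. This cycle is $\partial w$ for some $w\in\cU$. By \cite[Lemma 9.4]{J}, its class in $H^{1}(F',V)$ is represented, up to sign, by $\theta\mapsto\theta w-w$. This class extends over the ring of integers of $F'$ and specializes to that of $\gamma(b_{0},\cL_{0})$, so it is also represented by the pullback of $c_{0}$ to $G_{F'}$. After changing $w$ by an element of $V$, we thus have $\theta w-w=\pm c_{0}(\theta)$ for $\theta\in G_{F'}$. Choose a multiple $e'$ of $e$ with $\sigma^{e'}\in G_{F'}$. The cocycle relation gives
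\[ \nu(w)=\pm(\sigma^{e'}-1)^{-1}c_{0}(\sigma^{e'})=\pm(\sigma^{e}-1)^{-1}c_{0}(\sigma^{e}). \]
So one of $\pm w$ has the required property.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $V_{0}$ be the largest $\qit_{\ell}$-subspace of $V_{\qit}$ contained in $\nu(\cU)$. It is stable under $\sigma$. A subgroup of $V_{\qit}/V$ is the sum of a divisible group and a finite group, so there is a $c\ge0$ with
\[ \nu(\cU)\subset V_{0}+\ell^{-c}V. \]
By Lemma \ref{approx}, every simple tube lies in $V_{0}+\ell^{r-c}V$ for all $r$, hence in $V_{0}$. Lemma \ref{span} now gives $T_{\qit}\subset\nu(\cU)$.

We may assume that $\Phi$ is surjective. Write $\Sigma_{\qit}=\Sigma'\oplus\Sigma''$, where the eigenvalues of $\sigma$ are roots of unity on $\Sigma'$ and are not roots of unity on $\Sigma''$. Let $\operatorname{pr}$ be the projection to $\Sigma''$. For $w\in\cU$, the map $\Phi_{\qit}$ takes $w-\nu(w)$ into $\Sigma'$ and $\nu(w)$ into $\Sigma''$. So $\Phi_{\qit}\circ\nu=\operatorname{pr}\circ\Phi$. The vector space $\Phi_{\qit}(T_{\qit})$ is therefore contained in the finitely generated $\zit_{\ell}$-module $\operatorname{pr}(\Sigma)$, and must be zero.
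\end{proof}

\section{Proof of Theorems \ref{1} and \ref{2}}

Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field in which $\ell$ is invertible, and let $\alpha$ be the map from its \'etale site to its Zariski site. By the Rost--Voevodsky theorem \cite{V2}, in its Beilinson--Lichtenbaum form,
\[ CH^{d}(X,m;\zit/\ell^{r})=H^{2d-m}_{\mathrm{Zar}}(X,\tau_{\le d}R\alpha_{*}\mu_{\ell^{r}}^{\otimes d}). \]
This group injects into \'etale cohomology if $2d-m\le d+1$. It equals \'etale cohomology if $d\ge n$, because $R^{i}\alpha_{*}=0$ for $i>n$. So it is finite unless $m+2\le d\le n-1$; compare \cite[Lemma 2.4]{AZ}.

Unramified cohomology is $H^{q}_{\nr}=H^{0}(X,R^{q}\alpha_{*})$, the group of classes at the generic point which extend over all points of codimension $1$. The truncation triangle in weight $q-1$ gives an exact sequence
\begin{equation}\label{seq}
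H^{q}(X)\to H^{q}_{\nr}(X)\to CH^{q-1}(X,q-3;\zit/\ell^{r})\to H^{q+1}(X),
\end{equation}
where the omitted coefficients are $\zit/\ell^{r}(q-1)$. This shows that Corollary \ref{3} follows from the theorems. The triangle is defined in Voevodsky's category of effective motivic complexes, so correspondences of degree $0$ between smooth projective varieties act on \eqref{seq} \cite{V1}. We put
\[ \widehat H^{q}_{\nr}(X)=\varprojlim_{r}H^{q}_{\nr}(X,\zit/\ell^{r}(q-1)). \]

Now let $X$ be as in one of the two theorems, and suppose that $m+2\le d\le n-1$. Set $q=m+3$ and $j=d-m-2$, so that $j\ge0$ and $q+j\le n$.

In the situation of Theorem \ref{1} we take $N=2$ and choose $a$ as follows. Every elliptic curve over $k$ has the form \eqref{curve}. Each $E_{i}$ is isogenous to infinitely many pairwise non-isomorphic curves, since either $\operatorname{char}k=0$ or $j(E_{i})$ is transcendental. So the triples $a$ with $C_{i}$ isogenous to $E_{i}$ for $i=1,2,3$ are Zariski dense in $k^{3}$, and one of them lies in $M(k)$. In characteristic $0$, the isogenies give an unramified map $Y_{a}\to X$. Thus Theorem \ref{1}(i) is a special case of Theorem \ref{2}.

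Choose a finitely generated subfield $K\subset k$ over which all the data are defined. We shall replace $K$ by finite extensions so that the correspondences below are defined over it. The map $CH^{d}(X_{\Kb},m;\zit/\ell)\to CH^{d}(X_{k},m;\zit/\ell)$ is injective, because $k$ is a union of smooth $\Kb$-algebras, each of which has a $\Kb$-point. We may therefore assume $k=\Kb$.

Let $L$ denote intersection with an ample divisor on $X$. The Lefschetz standard conjecture holds for Abelian varieties and for products of curves \cite[\S2]{K}. That is, for $i\le n$, a nonzero multiple of the inverse of $L^{n-i}:H^{i}(X,\qit_{\ell})\to H^{2n-i}(X,\qit_{\ell}(n-i))$ is induced by a correspondence with integer coefficients.

\begin{Lem}\label{theta}
There is a correspondence $\Theta$ of degree $0$ from $Y$ to $X$ such that, for some $\tau\in T$ and $\beta\in H^{m}(X,\zit_{\ell}(m))$, the class $\Theta_{*}\tau\cup\beta$ has infinite order in $\widehat H^{q}_{\nr}(X)$.
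\end{Lem}
\begin{proof}
In case (ii) of Theorem \ref{1}, let $\Theta_{*}$ be pullback along $X\to E_{1}\times E_{2}\times E_{3}\to Y$, where the second map is a product of isogenies. As $N=2$, the module $T$ is the full tensor product of the $H^{1}(C_{i})$. So $\Theta_{*}T$ has finite index in the tensor product of the $H^{1}(E_{i})$, $i\le3$, and the claim follows from Proposition \ref{charp}.

In the case of Theorem \ref{2}, let $\Theta_{*}$ be $f_{*}:H^{3}(Y)\to H^{2n-3}(X)$ followed by a nonzero multiple of the inverse of $L^{n-3}$. Embed $\Kb$ in $\cit$ and consider
\[ \omega=\frac{dx_{1}}{y_{1}}\wedge\frac{dx_{2}}{y_{2}}\wedge\frac{dx_{3}}{y_{3}}\in T_{\cit}. \]
The forms $x_{1}^{j_{1}}x_{2}^{j_{2}}x_{3}^{j_{3}}\omega$, $0\le j_{i}\le N-2$, are a basis of $H^{0}(Y,\Omega^{3})$. They are orthogonal for the Hodge inner product, since $\mu_{N}^{3}$ acts on them by distinct characters. The bundle $\Omega^{1}_{X}$ is globally generated, so by hypothesis there is an $\eta\in H^{0}(X,\Omega^{3})$ with $f^{*}\eta$ nonzero at a point where $x_{1}=x_{2}=x_{3}=0$. The coefficient of $\omega$ in $f^{*}\eta$ is then nonzero, and
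\[ \int_{X}f_{*}\omega\wedge\overline\eta=\int_{Y}\omega\wedge\overline{f^{*}\eta}\ne0. \]
Hence $\Theta_{*}\omega$ is a nonzero holomorphic $3$-form. Since $\Omega^{1}_{X}$ is globally generated and $m+3\le n$, its product with some holomorphic $m$-form is nonzero.

The correspondence $\Pi=\big(\sum_{g\in G}g\big)\prod_{i}(1-\iota_{i})$ acts on $H^{*}(Y)$ as a nonzero multiple of the projector onto $T$. We have shown that the correspondence from $Y\times X$ to $X$ which induces $\tau\otimes\beta\mapsto\Theta_{*}\Pi_{*}\tau\cup\beta$ is nonzero on holomorphic $q$-forms. The claim now follows from Proposition \ref{char0}.
\end{proof}

Since $j\le n-q$, there is a correspondence $\Lambda$ of degree $-j$ on $X$ such that $\Psi=\Lambda\circ L^{j}$ acts on $H^{q}(X,\zit_{\ell})$ as multiplication by a nonzero integer. Suppose that $CH^{d}(X,m;\zit/\ell)$ is finite. Then so are $CH^{d}(X,m)\otimes\zit/\ell$ and $CH^{d}(X,m-1)[\ell]$, and the universal coefficient sequences show that
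\[ \varprojlim_{r}CH^{d}(X,m;\zit/\ell^{r}) \]
is a finitely generated $\zit_{\ell}$-module. As $d=q-1+j$, the action of $\Psi$ on $\varprojlim CH^{q-1}(X,m;\zit/\ell^{r})$ factors through this module. By \eqref{seq}, the kernel of
\[ \widehat H^{q}_{\nr}(X)\to\varprojlim_{r}CH^{q-1}(X,m;\zit/\ell^{r}) \]
is a quotient of $H^{q}(X,\zit_{\ell}(q-1))$. It follows that $\Psi_{*}\widehat H^{q}_{\nr}(X)$ is finitely generated.

An element of $\cU$ is defined outside a subset of codimension $2$, so it gives an element of $\widehat H^{3}_{\nr}(Y_{\Kb})$. We thus obtain a $G_{K}$-equivariant map
\[ \Phi:\cU\to\operatorname{Hom}\big(H^{m}(X,\zit_{\ell}(m)),\Psi_{*}\widehat H^{q}_{\nr}(X)\big),\qquad\Phi(w)(\beta)=\Psi_{*}(\Theta_{*}w\cup\beta), \]
with finitely generated target. By Proposition \ref{key}, $\Phi(T)$ is torsion. But for $\tau\in T$, the class $\Phi(\tau)(\beta)$ is a nonzero integer times $\Theta_{*}\tau\cup\beta$. This contradicts Lemma \ref{theta}, and both theorems are proved. \qed

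\section{Appendix}

Here we prove the two nonvanishing statements used in Lemma \ref{theta}. They are insensitive to Tate twists.

\begin{Prop}\label{char0}
Let $X$ and $X'$ be smooth projective varieties over a finitely generated field $K$ of characteristic $0$. Let $\Xi$ be a correspondence of degree $0$ from $X'$ to $X$ which is nonzero on $H^{0}(X',\Omega^{q})$. Then, for every prime $\ell$, some class in $\Xi_{*}H^{q}(X'_{\Kb},\zit_{\ell})$ has infinite order in $\widehat H^{q}_{\nr}(X_{\Kb})$.
\end{Prop}
\begin{proof}
Embed $K$ in a finite extension of $\qit_{\ell}$, and view $X$ as a rigid space of dimension $n$ over $\cit_{\ell}$. By \cite[\S3]{Sz2}, there is a Galois-equivariant spectral sequence
\[ E_{2}^{i,j}=H^{i}(X,\Omega^{j})(-j)\Longrightarrow H^{i+j}(X_{\text{pro\'et}},\widehat\cO)=H^{i+j}(X,\qit_{\ell})\otimes\cit_{\ell}. \]
It is the Leray spectral sequence for the map from the pro-\'etale site to the \'etale site. Let $HT$ be its edge map to $H^{0}(X,\Omega^{q})(-q)$. The Hodge--Tate decomposition is compatible with correspondences \cite{F}, so $\Xi_{*}H^{q}(X',\qit_{\ell})\otimes\cit_{\ell}$ contains a copy of $\cit_{\ell}(-q)$. The kernel of $HT$ is an iterated extension of modules $\cit_{\ell}(-j)$ with $j<q$, and by Tate's theorem it contains no such copy. So there is an $\omega\in\Xi_{*}H^{q}(X',\zit_{\ell})$ with $HT(\omega)\ne0$. It now suffices to show that $HT$ kills every class $\omega\in H^{q}(X,\zit_{\ell})$ which, for each $r$, vanishes modulo $\ell^{r}$ on some dense Zariski open set.

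Being smooth, $X$ contains a closed polydisc as an open subspace. Hence it contains an open affinoid $U$ with ring of integral functions $R=\cO_{\cit_{\ell}}\langle x_{1}^{\pm1},\dots,x_{n}^{\pm1}\rangle$. For $\varphi\in R$ of Gauss norm $1$, let $R_{\varphi}=R\langle1/\varphi\rangle$ and let $U_{\varphi}\subset U$ be the corresponding affinoid. Extracting all $\ell$-power roots of the $x_{i}$ gives an affinoid perfectoid cover of $U_{\varphi}$ with group $\zit_{\ell}^{n}$. Its integral ring is the completed direct sum of the modules $R_{\varphi}x^{\mathbf e}$, for $\mathbf e\in(\zit[1/\ell]\cap[0,1))^{n}$. The continuous cohomology of $\zit_{\ell}^{n}$ with values in this ring is almost isomorphic to the pro-\'etale cohomology of $\widehat\cO^{+}$ on $U_{\varphi}$, and the contribution of the summands with $\mathbf e\ne0$ is killed by $\ell$; see \cite[Lemmas 4.10, 5.5 and 5.6]{Sz1}. The same holds modulo $\ell^{r}$. So the natural maps
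\[ \textstyle\bigwedge^{q}R^{n}\to H^{q}(U,\widehat\cO^{+}),\qquad\bigwedge^{q}(R_{\varphi}/\ell^{r})^{n}\to H^{q}(U_{\varphi},\widehat\cO^{+}/\ell^{r}), \]
which are compatible with each other, have kernel and cokernel killed by $\ell^{2}$.

Choose $\psi\in\bigwedge^{q}R^{n}$ mapping to the image of $\ell^{2}\omega$. Every dense Zariski open subset of $X$ contains some $U_{\varphi}$. So for each $r$ there is a $\varphi$ with $\ell^{2}\psi=0$ in $\bigwedge^{q}(R_{\varphi}/\ell^{r})^{n}$. The map $R/\ell^{r}\to R_{\varphi}/\ell^{r}$ is injective, because the Gauss norm is multiplicative. Hence $\ell^{2}\psi$ is divisible by every power of $\ell$, and $\psi=0$. Thus $\omega$ vanishes in $H^{q}(U,\widehat\cO)$. The form $HT(\omega)$ is then zero on $U$, and so on $X$.
\end{proof}

\begin{Prop}\label{charp}
Let $X=E_{1}\times\dots\times E_{n}$ and $\ell$ be as in Theorem \ref{1}(ii). There are classes $\beta_{i}\in H^{1}(E_{i},\zit_{\ell}(1))$ such that $\beta_{1}\cup\dots\cup\beta_{q}$ has infinite order in $\widehat H^{q}_{\nr}(X)$ for all $q\le n$.
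\end{Prop}
\begin{proof}
It is enough to treat $q=n$, and we may replace $k$ by its completion. Each $E_{i}$ is then a Tate curve $\mathbb G_{m}/\langle\theta_{i}\rangle$. Choose compatible $\ell$-power roots of $\theta_{i}$. The isogenies
\[ \mathbb G_{m}/\langle\theta_{i}^{1/\ell^{r}}\rangle\to\mathbb G_{m}/\langle\theta_{i}\rangle,\qquad x\mapsto x^{\ell^{r}}, \]
are $\mu_{\ell^{r}}$-torsors and define $\beta_{i}$. The torus $|x_{1}|=\dots=|x_{n}|=1$ is an open affinoid of $X$, so $k(X)$ embeds in $F=\operatorname{Frac}k\langle x_{1}^{\pm1},\dots,x_{n}^{\pm1}\rangle$. The class $\beta_{1}\cup\dots\cup\beta_{n}$ restricts to the symbol
\[ \{x_{1},\dots,x_{n}\}\in K^{M}_{n}(F)/\ell^{r}=H^{n}(F,\zit/\ell^{r}(n)), \]
where the equality is the norm residue isomorphism \cite{V2}.

For a nonzero convergent Laurent series $\varphi$, let $\operatorname{ord}\varphi\in\zit^{n}$ be the lexicographically smallest exponent among its terms of maximal absolute value. Together with the Gauss norm, this defines a valuation of $F$. So for $\varphi\in F\setminus\{0,1\}$, either $\operatorname{ord}\varphi$ and $\operatorname{ord}(1-\varphi)$ are equal or one of them is zero. Therefore
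\[ \{\varphi_{1},\dots,\varphi_{n}\}\mapsto\det(\operatorname{ord}\varphi_{1},\dots,\operatorname{ord}\varphi_{n}) \]
is a well-defined homomorphism $K^{M}_{n}(F)\to\zit$. It sends $\{x_{1},\dots,x_{n}\}$ to $1$. This symbol thus has order $\ell^{r}$ modulo $\ell^{r}$, for every $r$.
\end{proof}

\end{document}
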